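\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\cl}{\mathrm{C}^*_\lambda}
\newcommand{\fb}{\partial_F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Strict comparison and normal subgroups]{Strict comparison and normal subgroups of C*-simple groups}
\author{Claude}
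\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that strict comparison for the reduced C*-algebra of a countable C*-simple group is decided by any one of its non-trivial normal subgroups. Specifically, the group is C*-selfless if and only if this subgroup is contained in some C*-selfless subgroup. No exactness is assumed. It follows that C*-selflessness is closed under arbitrary extensions, and that the product of any two non-trivial C*-simple groups has strict comparison and stable rank one as soon as one of them contains a non-abelian free group. We obtain corresponding results for reduced crossed products. The proof combines boundary theory with the restricted isometry property of random matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. The simplicity of the reduced C*-algebra $\cl(G)$, and of the reduced crossed products $\rC(X) \times_\lambda G$, is now understood in dynamical terms. Kalantar-Kennedy \cite{KK} proved that $G$ is {\em C*-simple}, meaning that $\cl(G)$ is simple, precisely when it acts topologically freely on its Furstenberg boundary $\fb G$. Bray-Kennedy \cite{BK} recently proved that the crossed product of a minimal flow is simple precisely when a generic stabilizer is C*-simple.

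Much less is known about the structure of the resulting simple C*-algebras. The two basic regularity properties are stable rank one and strict comparison. For free groups, the first was established by Dykema-Haagerup-R{\o}rdam \cite{DHR}, and the second only recently by Amrutam-Gao-Kunnawalkam Elayavalli-Patchell \cite{AGKP}. Both follow from Robert's notion of selflessness \cite{Rob25}, which for a simple infinite-dimensional C*-algebra with a unique trace is in fact equivalent to strict comparison \cite{Rob26}. We say that $G$ is {\em C*-selfless} if $\cl(G)$ is selfless. Examples include groups with Ozawa's property PHP \cite{Oza}, non-trivial C*-simple linear groups \cite{Vig} and free Burnside groups of large odd exponent \cite{Cas}. The central problem is the following (see \cite[Problem XCI]{STW}).

\begin{question*}[Robert]
Is every non-trivial C*-simple group C*-selfless?
\end{question*}

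A basic structural fact about C*-simplicity is the extension theorem of Breuillard-Kalantar-Kennedy-Ozawa \cite[Theorem 1.4]{BKKO}: if $N$ is normal in $G$, then $G$ is C*-simple if and only if $N$ and its centralizer are. For selflessness, only special cases have been available. Ozawa's results on direct products \cite{Oza} require exactness or the stronger hypothesis of complete selflessness. Flores-Klisse-\'O Cobhthaigh-Pagliero \cite{FKOP} established strict comparison for finite-by-PHP groups, and Bell \cite{Bel} settled the case of subgroups of finite index.

Our main result shows that, for every C*-simple group, Robert's question can be localized to any non-trivial normal subgroup. Here $\tau$ is the canonical trace, $d_\tau$ is its dimension function and $\precsim$ denotes Cuntz subequivalence.

\begin{thmintro} \label{thmintro:groups}
Let $G$ be a countable C*-simple group and let $N$ be a non-trivial subnormal subgroup of $G$. The following are equivalent:
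\begin{enumerate}
\item $G$ is C*-selfless;
\item $N$ is contained in a C*-selfless subgroup of $G$;
\item For every non-zero $b \in \cl(N)_+$ there is $\gamma > 0$ such that every $c \in M_\infty(\cl(N))_+$ with $d_\tau(c) < \gamma$ satisfies $c \precsim b$ in $\cl(G)$.
\end{enumerate}
These conditions hold if $N$ is C*-selfless, and also if $N$ commutes with a non-abelian free subgroup of $G$.
\end{thmintro}

In particular, C*-selflessness is closed under arbitrary extensions. The theorem also produces C*-selfless groups from groups that are only known to be C*-simple. If $G_1$ and $G_2$ are non-trivial C*-simple groups and one of them contains $\bF_2$, then $\cl(G_1 \times G_2)$ has strict comparison and stable rank one.

Theorem \ref{thmintro:groups} comes from a result about crossed products. An action on a C*-algebra with a unique trace is {\em strongly outer} if every non-trivial group element induces an outer automorphism of the tracial weak closure.

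\begin{thmintro} \label{thmintro:crossed}
Let $B$ be a unital, separable, simple, infinite-dimensional C*-algebra with a unique trace, and let $Q$ be a countable group with a twisted action on $B$. Suppose that $Q$ is C*-simple or that the action is strongly outer. Then $B \times_\lambda Q$ is selfless if and only if $B$ is contained in a selfless C*-subalgebra of $B \times_\lambda Q$. In particular, if $B$ is selfless, then so is $B \times_\lambda Q$.
\end{thmintro}

We do not answer Robert's question in full. Theorem \ref{thmintro:groups} says nothing about simple groups, and it does not cover products in which neither factor has a C*-selfless subgroup.

As in the work of Matui-Sato \cite{MS} and Bell \cite{Bel}, the problem is to control positive elements of very small trace. When $Q$ is amenable, a standard lifting argument dominates these by small elements of $B$. That argument depends on exactness, and our main contribution is a substitute for it. Up to a small error, averaging over the boundary turns each vector in the range of a small element into a field of {\em sparse} vectors over $Q$. A single scalar matrix with the restricted isometry property then compresses all of these vectors at once. The estimate is pointwise over $Q$, so no approximation property of $Q$ is required.

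Section \ref{sec:control} introduces controlling subalgebras and shows that they detect strict comparison. Section \ref{sec:sparse} shows that $B$ controls $B \times_\lambda Q$ and proves Theorem \ref{thmintro:crossed}. Section \ref{sec:normal} contains the proof of Theorem \ref{thmintro:groups} and its consequences.

\section{Controlling subalgebras} \label{sec:control}

In this section, $D$ is a unital C*-algebra with a faithful tracial state $\tau$ such that $\pi_\tau(D)''$ is a $\mathrm{II}_1$ factor. We extend $\tau$ to $M_\infty(D) = \bigcup_m M_m(D)$ using the unnormalized trace on matrices. For $a \in M_\infty(D)_+$, the number $d_\tau(a)$ is the trace of the support projection $\supp(a)$. Note that $d_\tau((a-\eta)_+) \leq \tau(a)/\eta$ for $\eta > 0$. We say that $D$ has {\em strict comparison} if $d_\tau(a) < d_\tau(b)$ implies $a \precsim b$ for $a,b \in M_\infty(D)_+$.

We use the following standard facts about positive elements (see e.g.\ \cite{Ror92}).
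\begin{itemize}
\item If $a \leq b_1 + b_2 + \eta$, then $(a-\eta)_+ \precsim b_1 \oplus b_2$.
\item The elements $(x^*x-\eta)_+$ and $(xx^*-\eta)_+$ are Cuntz equivalent.
\item We have $a \precsim b$ if and only if for every $\eta > 0$ there is $\eta' > 0$ with $(a-\eta)_+ \precsim (b-\eta')_+$.
\end{itemize}
Every non-zero hereditary subalgebra of $M_m(D)$ is infinite-dimensional, since its weak closure is a corner of a $\mathrm{II}_1$ factor. Hence it contains arbitrarily many mutually orthogonal non-zero positive elements, and in particular non-zero positive elements with $d_\tau$ arbitrarily small.

Selflessness enters only through the following result, which is \cite[Theorem 3.1]{Rob25} together with \cite[Theorem 1.1]{Rob26}.

\begin{thm}[Robert] \label{thm:robert}
A unital infinite-dimensional C*-algebra is selfless with respect to a faithful tracial state $\tau$ if and only if it is simple, $\tau$ is its unique tracial state, and it has strict comparison with respect to $\tau$. In this case it has stable rank one.
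\end{thm}

The next lemma is well known; compare \cite[Lemma 1]{Bel}.

\begin{lem} \label{lem:tracial}
Let $a,b \in M_m(D)$ be positive contractions with $d_\tau(a) < d_\tau(b)$, and let $\delta > 0$. There is a positive contraction $r \in M_m(D)$ with $\tau(r) < \delta$ such that $(a-\eta)_+ \precsim b \oplus (r-\eta)_+$ for all $\eta > 0$.
\end{lem}

\begin{proof}
Choose $v \in M_m(\pi_\tau(D)'')$ with $v^*v = \supp(a)$ and $vv^* \leq \supp(b)$. By Kaplansky's theorem, there is a contraction $y \in M_m(D)$ close to $va^{1/2}$ in $2$-norm. For large $l$, the element $x = b^{1/l}y$ is also close to $va^{1/2}$. Hence we can arrange that $r = (a - x^*x)_+$ has trace less than $\delta$. Now $a \leq x^*x + (r-\eta)_+ + \eta$ and $x^*x \precsim b$.
\end{proof}

\begin{defn} \label{defn:control}
A unital C*-subalgebra $B \subseteq D$ {\em controls} $D$ if the following hold.
\begin{enumerate}
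\item[(C1)] For every non-zero $b \in D_+$ there is non-zero $c \in B_+$ with $c \precsim b$.
\item[(C2)] For all $a \in M_\infty(D)_+$, $\eta > 0$ and $\gamma > d_\tau(a)$, there is $c \in M_\infty(B)_+$ with $(a-\eta)_+ \precsim c$ and $d_\tau(c) < \gamma$.
\end{enumerate}
\end{defn}

\begin{rem} \label{rem:transitive}
By the third fact above, control is transitive: if $B$ controls $D$ and $D$ controls $D'$, then $B$ controls $D'$.
\end{rem}

It suffices to check (C2) on small elements.

\begin{lem} \label{lem:small}
Let $B \subseteq D$ be a unital infinite-dimensional C*-subalgebra. Suppose that for all $\eta,\gamma \in (0,1)$ there is $\delta > 0$ with the following property: for every positive contraction $a \in D$ with $\tau(a) < \delta$, there is $c \in M_\infty(B)_+$ with $(a-\eta)_+ \precsim c$ and $d_\tau(c) < \gamma$. Then {\rm (C2)} holds.
\end{lem}

\begin{proof}
Let $a$, $\eta$ and $\gamma$ be as in (C2). We can assume that $a$ is a contraction. Since $B$ has non-zero positive elements with $d_\tau$ arbitrarily small, a direct sum of copies of one of them gives a contraction $c_0 \in M_\infty(B)_+$ with $d_\tau(a) < d_\tau(c_0) < \gamma$. Fix $m$ with $a,c_0 \in M_m(D)$. Lemma \ref{lem:tracial} gives a positive contraction $r$ of arbitrarily small trace with $(a-\eta)_+ \precsim c_0 \oplus (r-\eta)_+$. Since $r \leq m \operatorname{diag}(r_{11},\dots,r_{mm})$,
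\[
(r-\eta)_+ \precsim \bigoplus_{i=1}^m (r_{ii} - \eta/m)_+.
\]
If $\tau(r)$ is small enough, then by hypothesis each summand is dominated by some $c_i \in M_\infty(B)_+$ with $d_\tau(c_i) < (\gamma - d_\tau(c_0))/m$. Take $c = c_0 \oplus \dots \oplus c_m$.
\end{proof}

\begin{prop} \label{prop:control}
Suppose that $B$ controls $D$. Then $D$ is selfless if and only if
\begin{enumerate}
\item[$(*)$] for every non-zero $b \in B_+$ there is $\gamma > 0$ such that every $c \in M_\infty(B)_+$ with $d_\tau(c) < \gamma$ satisfies $c \precsim b$ in $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Strict comparison clearly implies $(*)$. Conversely, assume $(*)$, and let $a,b \in M_m(D)$ be positive contractions with $d_\tau(a) < d_\tau(b)$.

Choose a positive element $z$ of norm one in the hereditary subalgebra generated by $b$ with $d_\tau(z) < d_\tau(b) - d_\tau(a)$. The elements
\[
b_1 = (1-2z)_+\, b\, (1-2z)_+ \quad \text{and} \quad b_2 = (z - 1/2)_+
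\]
are orthogonal and belong to this hereditary subalgebra, so $b_1 \oplus b_2 \precsim b$. Moreover, $d_\tau(b_1) \geq d_\tau(b) - d_\tau(z) > d_\tau(a)$. Applying (C1) to a non-zero diagonal entry of $b_2$ gives a non-zero $b_3 \in B_+$ with $b_3 \precsim b_2$. Let $\gamma$ be the constant provided by $(*)$ for $b_3$.

Fix $\eta > 0$. By Lemma \ref{lem:tracial}, there is $r \in M_m(D)_+$ with $d_\tau(r) < \gamma$ and $(a-\eta)_+ \precsim b_1 \oplus r$. Then $(a-2\eta)_+ \precsim b_1 \oplus (r-\eta')_+$ for some $\eta' > 0$. By (C2) and $(*)$, $(r-\eta')_+ \precsim b_3$. Hence $(a-2\eta)_+ \precsim b$. Since $\eta$ was arbitrary, $D$ has strict comparison.

It follows that $1$ is dominated by a multiple of any non-zero positive element, so $D$ is simple. Let $\rho$ be a tracial state on $D$ and let $a \in D_+$. If $k\, d_\tau(a) < l$, then $a \otimes 1_k \precsim 1_l$, and hence $k\, d_\rho(a) \leq l$. Thus $d_\rho \leq d_\tau$. Since $\rho(a) = \int_0^\infty d_\rho((a-t)_+)\,dt$, we obtain $\rho \leq \tau$, and so $\rho = \tau$. Now apply Theorem \ref{thm:robert}.
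\end{proof}

A commuting free group is enough to verify $(*)$. The argument is essentially the one used by Haagerup for quasitraces \cite{Haa14}.

\begin{lem} \label{lem:free}
Let $B$ be a unital simple C*-algebra with a unique tracial state $\tau$. Let $b \in B$ be a positive contraction and let $c \in M_m(B)_+$ satisfy $d_\tau(c) < \tau(b)/12$. Then $c \otimes 1 \precsim b \otimes 1$ in $B \otimes_{\min} \cl(\bF_\infty)$.
\end{lem}

\begin{proof}
Put $\gamma = \tau(b)/12$ and fix $\eta > 0$. Let $c' = f(c)$, where $f$ is continuous, $0 \leq f \leq 1$, $f(0) = 0$ and $f = 1$ on $[\eta,\infty)$. Then $(c-\eta)_+ \precsim (c'-1/2)_+$, and $c_0 = \sum_p c'_{pp} \in B$ has trace less than $\gamma$. By \cite{HZ}, $B$ has the Dixmier property, so there are unitaries $v_1,\dots,v_J$ and $v'_1,\dots,v'_K$ in $B$ with
\[
\frac1J \sum_j v_j^* b v_j \geq \frac{\tau(b)}{2}, \qquad \frac1K \sum_k v'_k c_0 v_k'^* \leq \gamma.
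\]
Enumerate the elements $(JK)^{-1/2} b^{1/2} v_j v'_k\, \rho_p \in M_{1,m}(B)$ as $(y_i)$, where $\rho_p$ is the $p$-th row of $c'^{1/2}$. Then $\sum_i y_i^* y_i \geq \tau(b)c'/2$ and $\sum_i y_i y_i^* \leq \gamma$.

Let $(s_i)$ be free generators, and let $P_i$ be the projection of $\ell^2(\bF_\infty)$ onto the words beginning with $s_i^{-1}$. Write $x = \sum_i y_i \otimes \lambda(s_i)$ as $T + T'$, where $T' = \sum_i y_i \otimes \lambda(s_i) P_i$. The $P_i$ are mutually orthogonal, so $\|T'\|^2 \leq \gamma$. The operators $\lambda(s_i)(1-P_i)$ have mutually orthogonal ranges, so
\[
T^*T = \sum_i y_i^*y_i \otimes (1-P_i) \geq \frac{\tau(b)}{2}\, c' \otimes 1 - \gamma.
\]
Since $T^*T \leq 2x^*x + 2\gamma$, it follows that $c' \otimes 1 \leq 4\tau(b)^{-1}x^*x + 1/2$. Therefore $(c-\eta)_+ \otimes 1 \precsim x^*x \precsim b \otimes 1$.
\end{proof}

\section{Sparse vectors and crossed products} \label{sec:sparse}

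Throughout this section, $B$ and $Q$ satisfy the hypotheses of Theorem~\ref{thmintro:crossed}, and $D = B \times_\lambda Q$ is the reduced twisted crossed product. Thus $D$ contains unitaries $(u_q)_{q \in Q}$ normalizing $B$, with $u_e = 1$ and $u_q u_r \in B u_{qr}$. The subspaces $Bu_q$ span a dense subspace of $D$, and there is a faithful conditional expectation $E : D \to B$ with $E(u_q) = 0$ for $q \neq e$. We write $\alpha_q = \operatorname{Ad} u_q$. Composing the trace on $B$ with $E$ gives a faithful trace $\tau$ on $D$.

We represent $D$ on
\[
H = L^2(D,\tau) = \bigoplus_{q \in Q} H_q,
\]
where $H_q$ is the closure of $Bu_q$. For $S \subseteq Q$, let $P_S$ be the projection onto $\bigoplus_{q \in S} H_q$. Then $P_S$ commutes with $B$, and $u_r P_S = P_{rS} u_r$.

Let $M \subseteq \tM$ be the weak closures of $B \subseteq D$. Then $M$ is a $\mathrm{II}_1$ factor, and the action is strongly outer if and only if $M' \cap \tM = \bC$. If $Q$ is C*-simple, then its non-trivial conjugacy classes are infinite, so the center of $\tM$ is contained in $M$. In either case $\tM$ is a $\mathrm{II}_1$ factor, and Section \ref{sec:control} applies.

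We require the following form of the restricted isometry property, which goes back to Kashin \cite{Kas} and Cand\`es-Tao \cite{CT}.

\begin{lem} \label{lem:rip}
For $\beta \in (0,1)$ there are $\eps, L, n_0 > 0$ with the following property. For every $n \geq n_0$, there are $k \leq \beta n$ and a scalar $k \times n$ matrix $R$ such that $\|R\| \leq L$ and $\|Rv\| \geq \|v\|$ for every $v \in \bC^n$ with at most $\eps n$ non-zero entries.
\end{lem}

\begin{proof}
Choose $\eps \leq \beta/32$ with $\eps \log(3/\eps) < \beta/64$. For large $n$, put $k = \lfloor \beta n \rfloor \geq \beta n/2$ and $s = \lfloor \eps n \rfloor \leq k/16$. Let $\Gamma$ be a $k \times n$ matrix of independent real standard Gaussians. By \cite[Theorem II.13]{DS}, a given $k \times s$ submatrix has least singular value below $\sqrt{k} - \sqrt{s} - t$ with probability at most $\exp(-t^2/2)$, and $\|\Gamma\| \leq 3\sqrt{n}$ with probability tending to one. Take $t = \sqrt{k}/4$. There are at most $(3/\eps)^{\eps n}$ such submatrices, so with probability tending to one they all have least singular value at least $\sqrt{k}/2$. Take $R = 2\Gamma/\sqrt{k}$ and $L = 9/\sqrt{\beta}$.
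\end{proof}

The next lemma is the key step.

\begin{lem} \label{lem:compress}
Let $\beta,\eps,L,n_0$ be as in Lemma \ref{lem:rip} and let $n \geq n_0$. Let $t_1,\dots,t_n \in Q$ and $S_1,\dots,S_n \subseteq Q$ be such that
\begin{equation} \label{eq:sparse}
|\{i : q \in t_i(Q \setminus S_i)\}| \leq \eps n \quad \text{for all } q \in Q.
\end{equation}
Let $w \in B_+$ and $z_1,\dots,z_n \in B$ satisfy $u_{t_i} z_i \in \overline{wD}$ and $p := \sum_i z_i^* z_i \leq 1$. Define $Z : H \to H^n$ by $Z\xi = (P_{S_i} z_i \xi)_i$. If $a \in D$ is a positive contraction with
\[
\|ZaZ^*\| \leq \frac{\eta}{4(L+1)^2},
\]
then $(a-\eta)_+ \precsim (w \otimes 1_k) \oplus (1-p-\eta/2)_+$ for some $k \leq \beta n$.
\end{lem}

\begin{proof}
Let $R$ be the $k \times n$ matrix from Lemma \ref{lem:rip}, let $Y$ be the column $(u_{t_i}z_i)_i$ and let $x = RY \in M_{k,1}(D)$. The entries of $x$ belong to $\overline{wD}$, so $x^*x \precsim w \otimes 1_k$. Write $Y = Y_0 + Y_1$, where
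\[
Y_0 = (u_{t_i} z_i P_{Q \setminus S_i})_i, \qquad Y_1 = (u_{t_i} z_i P_{S_i})_i.
\]
Let $\xi \in H$. By \eqref{eq:sparse}, for each $q \in Q$ the component of $Y_0\xi$ in $H_q \otimes \bC^n$ has at most $\eps n$ non-zero coordinates. Since $R$ acts on each of these components separately, $\|RY_0\xi\| \geq \|Y_0\xi\|$. Also $\|Y_1\xi\| = \|Z\xi\|$. Therefore
\[
\|Y\xi\| \leq \|RY_0\xi\| + \|Z\xi\| \leq \|x\xi\| + (L+1)\|Z\xi\|.
\]
Since $Y^*Y = p$, this gives $p \leq 2x^*x + 2(L+1)^2 Z^*Z$. Now multiply on both sides by $a^{1/2}$, and use $\|a^{1/2}Z^*Za^{1/2}\| = \|ZaZ^*\|$ together with $1 - p \leq (1-p-\eta/2)_+ + \eta/2$. We obtain
\[
a \leq 2a^{1/2}x^*xa^{1/2} + a^{1/2}(1-p-\eta/2)_+a^{1/2} + \eta.
\]
This is an inequality in $D$, and the result follows.
\end{proof}

Condition \eqref{eq:sparse} is supplied by the Furstenberg boundary. Part (1) of the next lemma is a form of the averaging property of Haagerup \cite{Haa16} and Kennedy \cite{Ken}. Part (2) is a decomposition of the kind used by Bo\.zejko-Fendler \cite{BF}.

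\begin{lem} \label{lem:boundary}
Let $\eps > 0$. In each of the following statements, $n$ can be taken arbitrarily large.
\begin{enumerate}
\item Suppose that $Q$ is C*-simple and $F \subseteq Q \setminus \{e\}$ is finite. There is $U \subseteq Q$, independent of $\eps$, with $fU \cap U = \emptyset$ for $f \in F$, and there are $g_1,\dots,g_n \in Q$ with $|\{i : g_i q \notin U\}| \leq \eps n$ for all $q \in Q$.
\item Suppose that $Q$ is non-amenable. There are $t_1,\dots,t_n \in Q$ and $S_1,\dots,S_n \subseteq Q$ satisfying \eqref{eq:sparse} such that $|\{i : q \in S_i\}| \leq \eps n$ for all $q \in Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V \subseteq \fb Q$ be open and let $x_0 \in V$. Choose a continuous function $0 \leq \psi \leq 1$ supported in $V$ with $\psi(x_0) = 1$. Every probability measure $\nu$ on $\fb Q$ has $\delta_{x_0}$ in its orbit closure, so $\sup_g \int \psi(gx)\,d\nu(x) = 1$. By the Hahn-Banach theorem, there are $g_1,\dots,g_n \in Q$ with $\frac1n \sum_i \psi(g_i x) > 1-\eps$ for all $x$. Repeating the list makes $n$ as large as we like. Let $U = \{q \in Q : qx_0 \in V\}$. Then $|\{i : g_i q \notin U\}| \leq \eps n$ for all $q$.

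For (1), the action on $\fb Q$ is topologically free \cite{KK}, so we can choose $V$ with $fV \cap V = \emptyset$ for $f \in F$.

For (2), $\fb Q$ is non-trivial, so we can choose $V$ and $f \in Q$ with $fV \cap V = \emptyset$. For each of the $n^2$ pairs $(i,j)$, let $t_{ij} = g_i^{-1} f g_j$ and $S_{ij} = g_j^{-1}(Q \setminus U)$. Then $t_{ij}(Q \setminus S_{ij}) = g_i^{-1}fU \subseteq g_i^{-1}(Q \setminus U)$, so both multiplicities are at most $\eps n^2$.
\end{proof}

We next construct the elements $z_i$. Fix a free ultrafilter $\omega$ on $\mathbb{N}$. Let $B_\omega$ be the norm ultrapower of $B$, and let $M^\omega \subseteq \tM^\omega$ be the tracial ultrapowers. By Kaplansky's theorem, the canonical map $\pi : B_\omega \to M^\omega$ is surjective.

If the action is strongly outer, then $M' \cap \tM = \bC$. By a theorem of Popa \cite{Pop95} (see also \cite[Theorem 0.1]{Pop14}), this implies that $M^\omega$ contains a diffuse abelian von Neumann subalgebra $A_0$ that is free from $\tM$. We will use the standard estimate
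\begin{equation} \label{eq:free}
\|pxp\| \leq 2\tau(p)^{1/2}\|x\|,
\end{equation}
valid when $\tau(x) = 0$ and $p$ is a projection free from $x$. To see this, let $P$ be the projection of the free product Hilbert space onto the words beginning with a letter from $W^*(x)$. Then $x = Px + (1-P)xP$ and $PpP = \tau(p)P$, which gives \eqref{eq:free}.

\begin{lem} \label{lem:frame}
Let $n \geq 2$, let $t_1,\dots,t_n \in Q$ and let $\delta > 0$. There are $w \in B_+$ with $d_\tau(w) < 2/n$ and $z_1,\dots,z_n \in B$ such that
\[
u_{t_i}z_i \in \overline{wD}, \qquad \sum_i z_i^*z_i \leq 1, \qquad \tau\Big(\sum_i z_i^*z_i\Big) > 1-\delta.
\]
Suppose further that the action is strongly outer, that $F \subseteq Q$ is finite, and that $b_f \in B$ satisfies $\tau(b_fu_f) = 0$ for $f \in F$. Then we can also arrange that
\begin{equation} \label{eq:frame}
\big\| \big(z_i b_f \alpha_f(z_j)^*\big)_{i \in I, j \in J} \big\| < 2\Big(\frac{|I|+|J|}{n}\Big)^{1/2}\|b_f\| + \delta
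\end{equation}
for all $f \in F$ and all $I,J \subseteq \{1,\dots,n\}$.
\end{lem}

\begin{proof}
Approximate a projection in $M$ of trace $3/(2n)$ in $2$-norm by a positive contraction $y \in B$, and put $w = (y-1/2)_+$. For a good enough approximation, $1/n < d_\tau(w) < 2/n$. Put $w_i = u_{t_i}^* w u_{t_i} \in B$.

Choose projections $p_1,\dots,p_n \in M^\omega$ of trace $1/n$ summing to one. In the strongly outer case, choose them in $A_0$. Choose $v_i \in M^\omega$ with $v_i^*v_i = p_i$ and $v_iv_i^* \leq \supp(w_i)$. Write $p_I = \sum_{i \in I} p_i$. The column $(v_i)_{i \in I}$ is a partial isometry with initial projection $p_I$. Hence, in the strongly outer case, \eqref{eq:free} applied to $p_{I \cup J}$ gives
\[
\big\| \big(v_i b_f \alpha_f(v_j)^*\big)_{i \in I, j \in J} \big\| = \|p_I b_f u_f p_J\| \leq 2\Big(\frac{|I|+|J|}{n}\Big)^{1/2}\|b_f\|.
\]

Lift the column $(v_i)_i$ to a contractive column $(x_i)_i$ over $B_\omega$. For a matrix $X$ over $B_\omega$, we have $\|(1-h)X\| \to \|\pi(X)\|$ as $h$ runs through an approximate unit of $\ker \pi$. Hence there is a positive contraction $h \in \ker \pi$ such that the elements $(1-h)x_i$ satisfy the finitely many inequalities \eqref{eq:frame}, whenever these are required. They remain true for
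\[
z_i = w_i^{1/l}(1-h)x_i,
\]
since this only multiplies the matrices by diagonal contractions. Moreover,
\[
\tau\Big(\sum_i z_i^*z_i\Big) = \sum_i \tau(v_i^* w_i^{2/l} v_i) \longrightarrow 1 \quad \text{as } l \to \infty.
\]
Fix a large $l$. Represent $(x_i)_i$ by a sequence of contractive columns and $h$ by a sequence of positive contractions, and evaluate at a suitable index.
\end{proof}

\begin{prop} \label{prop:c2}
The inclusion $B \subseteq D$ satisfies {\rm (C2)}.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:small}. Fix $\eta,\gamma \in (0,1)$. Put $\beta = \gamma/4$, let $\eps,L,n_0$ be as in Lemma \ref{lem:rip}, and put $\theta = \eta/(4(L+1)^2)$. Let $a \in D$ be a positive contraction with $\tau(a) < \delta$. The constant $\delta$ will depend only on $\eta$ and $\gamma$.

In the first two cases below, we find data as in Lemma \ref{lem:compress} with
\begin{equation} \label{eq:goal}
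d_\tau(w) < 2/n, \qquad \tau(1-p) < \gamma\eta/4, \qquad \|ZaZ^*\| \leq \theta.
\end{equation}
This suffices, since then $c = (w \otimes 1_k) \oplus (1-p-\eta/2)_+$ dominates $(a-\eta)_+$ and satisfies $d_\tau(c) < 2\beta + \gamma/2 = \gamma$.

\smallskip
{\em Case 1: $Q$ is C*-simple.} Approximate $a$ within $\theta/4$ by a finite sum $\sum_{f \in F} a_fu_f$. Apply Lemma \ref{lem:boundary}(1) to $F \setminus \{e\}$, with $n \geq \max(n_0,2)$. Since $P_U a_f u_f P_U = 0$ for $f \in F \setminus \{e\}$,
\begin{equation} \label{eq:diagonal}
\|P_U a P_U - P_U E(a)\| \leq \theta/2.
\end{equation}
Condition \eqref{eq:sparse} holds with $t_i = g_i^{-1}$ and $S_i = U$. Let $w$ and $z_1',\dots,z_n'$ be the elements given by Lemma \ref{lem:frame}.

Let $0 \leq \psi \leq 1$ be a continuous function that equals one on $[0,\theta/4]$ and vanishes on $[\theta/2,1]$. Put $y = \psi(E(a)) \in B$ and $z_i = z_i'y$. Then $Z$ is the product of a contraction with $yP_U$, so \eqref{eq:diagonal} gives
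\[
\|ZaZ^*\| \leq \|yE(a)y\| + \theta/2 \leq \theta.
\]
Since $1 - y^2 \leq 4E(a)/\theta$, we have $\tau(1-p) \leq 4\delta/\theta + \delta$. Hence \eqref{eq:goal} holds if $\delta$ is small enough.

\smallskip
{\em Case 2: the action is strongly outer and $Q$ is non-amenable.} Take $\delta = \theta/4$. Approximate $a - \tau(a)$ within $\theta/4$ by a finite sum $\sum_{f \in F} b_fu_f$ whose terms all have trace zero. Choose $0 < \eps' \leq \eps$ and $0 < \delta' < \gamma\eta/4$ such that
\[
2(2\eps')^{1/2}\|b_f\| + \delta' \leq \frac{\theta}{2|F|} \quad \text{for } f \in F.
\]
Choose $t_i$ and $S_i$ by applying Lemma \ref{lem:boundary}(2) with $\eps'$, taking $n \geq \max(n_0,2)$. Then choose $w$ and $z_i$ by applying Lemma \ref{lem:frame} with $\delta'$. For $f \in F$,
\[
Zb_fu_fZ^* = \big(P_{S_i}\, z_i b_f \alpha_f(z_j)^*\, P_{fS_j}\big)_{i,j} \cdot (u_f \otimes 1_n).
\]
The matrix on the right is block diagonal with respect to $\bigoplus_q H_q \otimes \bC^n$. Its block at $q$ is the matrix in \eqref{eq:frame} with $I = \{i : q \in S_i\}$ and $J = \{j : f^{-1}q \in S_j\}$, acting on copies of $H_q$. Both sets have at most $\eps' n$ elements, so $\|Zb_fu_fZ^*\| \leq \theta/(2|F|)$. Since $\|Z\| \leq 1$, it follows that $\|ZaZ^*\| \leq \theta$. Hence \eqref{eq:goal} holds.

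\smallskip
{\em Case 3: the action is strongly outer and $Q$ is amenable.} Put $s = \eta^2/2$, and choose $\delta$ with $4\delta^{1/3} < \beta s$. Let $p \in A_0$ be a projection of trace $\beta$. The spectral projection $p'$ of $a$ for $[\delta^{1/3},1]$ has trace at most $\delta^{2/3}$, and $\|a - ap'\| \leq \delta^{1/3}$. Applying \eqref{eq:free} to $p'$ and $p - \beta$ gives
\[
\|a(p-\beta)a\| \leq 4\delta^{1/3} < \beta s.
\]
Lift $p$ to a sequence of positive contractions in $B$ and apply the function $t \mapsto (2t-1)_+$. This gives a lift $\tilde p \in B_\omega$ whose terms satisfy $d_\tau < 2\beta$ along $\omega$.

Let $C \subseteq D_\omega$ be the closed span of the subspaces $B_\omega u_q$. For finite $\Phi \subseteq Q$, the map
\[
x \mapsto \frac{1}{|\Phi|}\sum_{q,r \in \Phi} u_qE(u_q^*xu_r)u_r^* = \sum_{f \in Q} \frac{|\Phi \cap f\Phi|}{|\Phi|}\,E(xu_f^*)u_f
\]
is unital and completely positive on $D_\omega$. Along a F{\o}lner sequence, these maps converge pointwise to the identity on $C$. It follows that the kernel of $C \to \tM^\omega$ is the closed span of the subspaces $(\ker\pi)u_q$. Therefore there is a positive contraction $h \in \ker\pi$ with $\|(1-h)a(\tilde p-\beta)a\| < \beta s$.

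Evaluating at a suitable index gives positive contractions $p_0,h_0 \in B$ such that $d_\tau(p_0) < 2\beta$, $\tau(h_0) < \gamma s/4$ and
\[
\beta(1-h_0)a^2(1-h_0) \leq (1-h_0)ap_0a(1-h_0) + \beta s.
\]
Hence $(a(1-h_0)^2a - s)_+ \precsim p_0$. Since
\[
a^2 \leq (a(1-h_0)^2a-s)_+ + a(2h_0-s)_+a + \eta^2,
\]
the element $c = p_0 \oplus (2h_0-s)_+$ dominates $(a^2-\eta^2)_+$, and hence $(a-\eta)_+$. Finally, $d_\tau(c) < 2\beta + \gamma/2 = \gamma$.
\end{proof}

\begin{prop} \label{prop:c1}
The inclusion $B \subseteq D$ satisfies {\rm (C1)}.
\end{prop}

\begin{proof}
Let $b \in D_+$ be non-zero. We can assume that $\|E(b)\| = 1$.

Suppose that the action is strongly outer, so that $\alpha_q$ is outer on $B$ for $q \neq e$. Given finitely many $b_f \in B$ with $f \neq e$, Kishimoto's lemma \cite[Lemma 3.2]{Kis} provides a positive contraction $x \in B$ with $\|xE(b)x\|$ arbitrarily close to one and each $\|xb_f\alpha_f(x)\|$ arbitrarily small. Hence we can arrange that $\|xbx - xE(b)x\| < 1/2 < \|xE(b)x\|$. Then $c = (xE(b)x-1/2)_+$ is non-zero and $c \precsim b$.

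Now suppose that $Q$ is C*-simple, and fix $\eps > 0$ with $\frac38(1-\eps) - 2\|b\|\sqrt{\eps} \geq \frac14$. As in \eqref{eq:diagonal}, Lemma \ref{lem:boundary}(1) gives $U$ and $g_1,\dots,g_n$ such that
\[
\|P_UbP_U - P_UE(b)\| \leq 1/8 \quad \text{and} \quad \sum_i P_{g_i^{-1}(Q \setminus U)} \leq \eps n.
\]
Choose mutually orthogonal non-zero positive elements $c_1,\dots,c_n$ in the hereditary subalgebra of $B$ generated by $(E(b)-1/2)_+$. Put $c_i' = u_{g_i}^*c_iu_{g_i}$.

There are a non-zero $c \in B_+$ and $x_i \in \overline{c_i'B}$ with $x_i^*x_i = c$ for all $i$. Indeed, suppose $c$ and $x_1,\dots,x_{i-1}$ have been found, with polar decompositions $x_j = v_jc^{1/2}$. By simplicity there is a non-zero $x_i \in c_i'Bc$, and we replace $c$ by $x_i^*x_i$ and each earlier $x_j$ by $v_j|x_i|$.

Let $x = n^{-1/2}\sum_i u_{g_i}x_i$. The range of the $i$-th summand lies in the closed range of $c_i$. These subspaces are mutually orthogonal and invariant under $P_U$. Hence $x^*x = c$, and for $\xi \in H$ the vector $\zeta = x\xi$ satisfies
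\[
\|P_{Q \setminus U}\zeta\|^2 = \frac1n\sum_i \|P_{g_i^{-1}(Q \setminus U)}c^{1/2}\xi\|^2 \leq \eps\|\zeta\|^2.
\]
Moreover, $P_U\zeta$ lies in the spectral subspace of $E(b)$ for $[1/2,1]$. Therefore
\[
\langle b\zeta,\zeta\rangle \geq \langle bP_U\zeta,P_U\zeta\rangle - 2\|b\|\sqrt{\eps}\,\|\zeta\|^2 \geq \tfrac14\|\zeta\|^2.
\]
Thus $c \leq 4x^*bx$, and so $c \precsim b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:crossed}]
By Propositions \ref{prop:c2} and \ref{prop:c1}, $B$ controls $D$. If $B$ is contained in a selfless subalgebra of $D$, then strict comparison in that subalgebra gives condition $(*)$, with $\gamma = d_\tau(b)$. Hence $D$ is selfless by Proposition~\ref{prop:control}. The converse is trivial.
\end{proof}

\section{Normal subgroups} \label{sec:normal}

The following holds for every C*-simple group, selfless or not.

\begin{prop} \label{prop:normal}
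Let $G$ be a countable C*-simple group and let $N$ be a non-trivial subnormal subgroup. Then $\cl(N)$ controls $\cl(G)$.
\end{prop}

\begin{proof}
Normal subgroups of C*-simple groups are C*-simple \cite[Theorem 1.4]{BKKO}, so by Remark \ref{rem:transitive} we can assume that $N$ is normal. Let $C$ be the centralizer of $N$, and let $K = NC$. The subgroups $N$, $C$ and $K$ are normal, and hence C*-simple. In particular, their reduced C*-algebras have unique traces \cite[Theorem 1.3]{BKKO}, and their non-trivial conjugacy classes are infinite.

Since $N$ has trivial center, $K = N \times C$. Thus $\cl(K)$ is the reduced crossed product of $\cl(N)$ by the trivial action of the C*-simple group $C$. By Propositions \ref{prop:c2} and \ref{prop:c1}, $\cl(N)$ controls $\cl(K)$.

Next, $\cl(G)$ is a reduced twisted crossed product of $\cl(K)$ by $G/K$. Suppose that $g \in G$ has a finite $K$-conjugacy class. Then $g$ centralizes a normal subgroup $K_0$ of finite index in $K$. For $k \in K$, the element $k^{-1}gkg^{-1} \in K$ centralizes $K_0$, so it has a finite $K$-conjugacy class and is therefore trivial. Hence $g$ centralizes $K$. In particular $g \in C \subseteq K$, and so $g = e$. It follows that $L(K)' \cap L(G) = \bC$, i.e.\ the action of $G/K$ is strongly outer. By the same propositions, $\cl(K)$ controls $\cl(G)$. Remark \ref{rem:transitive} completes the proof.
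\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:groups}]
The implication (1) $\Rightarrow$ (2) is trivial, and (2) $\Rightarrow$ (3) follows from Theorem \ref{thm:robert}. The implication (3) $\Rightarrow$ (1) follows from Propositions \ref{prop:normal} and \ref{prop:control}.

If $N$ is C*-selfless, then (2) holds. Suppose instead that $N$ commutes with a non-abelian free subgroup, and hence with a copy of $\bF_\infty$. Since $N$ has trivial center, $G$ contains $N \times \bF_\infty$, so $\cl(G)$ contains $\cl(N) \otimes_{\min} \cl(\bF_\infty)$. Condition (3) now follows from Lemma \ref{lem:free}.
\end{proof}

\begin{cor} \label{cor:groups}
Let $G$, $G_1$ and $G_2$ be countable groups.
\begin{enumerate}
\item If $N$ is a C*-selfless normal subgroup of $G$, then $G$ is C*-selfless if and only if the centralizer of $N$ is C*-simple.
\item If $N$ is a C*-selfless normal subgroup of $G$ and $G/N$ is C*-simple, then $G$ is C*-selfless. In particular, C*-selflessness is closed under extensions.
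\item If $G_1$ and $G_2$ are non-trivial and C*-simple, and $G_2$ contains a C*-selfless subgroup, for example $\bF_2$, then $G_1 \times G_2$ is C*-selfless.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{thmintro:groups} and \cite[Theorem 1.4]{BKKO}. Part (2) follows from Theorem \ref{thmintro:crossed}. For (3), let $\Gamma \leq G_2$ be C*-selfless. Then $G_1 \times \Gamma$ is C*-selfless by (2), and it contains the normal subgroup $G_1$ of the C*-simple group $G_1 \times G_2$. Now apply Theorem \ref{thmintro:groups}.
\end{proof}

In the next corollary, $B$ is not assumed to be exact or to have any comparison property.

\begin{cor}
Let $G$ be a countable C*-simple group containing $\bF_2$. Then $B \otimes_{\min} \cl(G)$ is selfless for every unital, separable, simple, infinite-dimensional C*-algebra $B$ with a unique trace.
\end{cor}

\begin{proof}
By Propositions \ref{prop:c2} and \ref{prop:c1}, applied to the trivial action, $B$ controls the tensor product. Lemma \ref{lem:free} gives condition $(*)$ of Proposition~\ref{prop:control}.
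\end{proof}

For crossed products of flows we obtain the following, again with no assumption of exactness.

\begin{cor}
Let $G$ be a countable group acting freely on the Cantor set $X$. Suppose that some infinite amenable normal subgroup $N$ acts minimally and uniquely ergodically. Then $\rC(X) \times_\lambda G$ is selfless.
\end{cor}

\begin{proof}
The C*-algebra $B = \rC(X) \times_\lambda N$ is simple and nuclear, with a unique trace. The action of $N$ is almost finite \cite{GL,KS}, so $B$ is $\mathcal{Z}$-stable \cite{Ker} and has strict comparison \cite{Ror04}. Hence $B$ is selfless by Theorem \ref{thm:robert}. The unique $N$-invariant probability measure $\mu$ is $G$-invariant. By freeness, $L^\infty(X,\mu)$ is maximal abelian in $L^\infty(X,\mu) \rtimes G$. Since $N$ is ergodic, the weak closure of $B$ therefore has trivial relative commutant. Thus the twisted action of $G/N$ on $B$ is strongly outer, and Theorem \ref{thmintro:crossed} applies.
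\end{proof}

\begin{rem}
By Corollary \ref{cor:groups}, every non-trivial countable C*-simple group $G$ is a direct factor of the C*-selfless group $G \times \bF_2$. Hence the converse permanence property, that C*-selflessness passes to non-trivial normal subgroups, is equivalent to an affirmative answer to Robert's question.
\end{rem}

We finish with a family of examples in which neither of the constituent groups is assumed to be C*-selfless or exact.

\begin{exam}
Let $\Lambda$ be any countable C*-simple group containing $\bF_2$, and let $\Gamma$ be any countable group acting faithfully on a countable set $I$ with at least two points. The base $\bigoplus_I \Lambda$ of the wreath product $G = \Lambda \wr_I \Gamma$ is C*-simple and has trivial centralizer, so $G$ is C*-simple \cite[Theorem 1.4]{BKKO}. Each coordinate copy of $\Lambda$ is subnormal in $G$ and commutes with a free subgroup of another copy. By Theorem \ref{thmintro:groups}, $G$ is C*-selfless. In particular, $\cl(G)$ has strict comparison and stable rank one.
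\end{exam}

\end{document}
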